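\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\newtheorem{bigprop}[bigthm]{Proposition}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{setF}{Setting (F)}
\numberwithin{equation}{section}
\newcommand{\CX}{\mathcal X}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\BD}{\mathbb D}
\newcommand{\E}{\mathbf E}
\newcommand{\D}{\mathbf D}
\newcommand{\om}{\omega}
\newcommand{\vph}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\db}{\bar\partial}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\PSH}{PSH}
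\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Av}{Av}

\title{Positivity of K\"ahler--Einstein currents on families of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a family of K-stable Fano varieties with arbitrary klt singularities, the fibrewise K\"ahler--Einstein metrics define a current on the total space. We prove that this current becomes positive after adding a multiple of the Weil--Petersson current. This is a Fano counterpart of the positivity theorem of Schumacher and P\u aun. As an application, the bisectional curvature of the Weil--Petersson metric stays bounded below when Fano manifolds degenerate to a K-stable variety. The main tool is a linear stability estimate for supersolutions of the singular K\"ahler--Einstein equation. We also prove two conjectures of Pan and Trusiani on quasi-plurisubharmonic functions in K\"ahler families.
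\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

When every fibre of a family $\pi:\CX\to B$ has a unique K\"ahler--Einstein metric of nonzero curvature, the volume forms define a hermitian metric on $K_{\CX/B}$. Its curvature is prescribed along the fibres. In the transverse directions, it records how the metrics vary. For canonically polarized manifolds, Schumacher \cite{Sch12} proved that this curvature is semi-positive. His theorem was extended to twisted, conic and singular metrics by P\u aun \cite{Pau}, Guenancia \cite{Gue} and Cao--Guenancia--P\u aun \cite{CGP1}. Semi-positivity fails for Ricci-flat fibres \cite{CGP2}. For smooth Calabi--Yau families, Braun--Choi--Schumacher \cite{BCS} restored it by adding a multiple of the Weil--Petersson form, using a lower bound on the Green function.

For Fano varieties, the algebraic picture is known. Codogni--Patakfalvi \cite{CP} showed that, in a uniformly K-stable family, $-K_{\CX/B}$ becomes nef after adding a multiple of the CM line bundle. On the metric side, Berman \cite{Ber} studied smooth families through the relative K\"ahler--Ricci flow. Spotti--Sun--Yao \cite{SSY} and Li--Wang--Xu \cite{LWX} obtained continuity results for smoothable varieties. When all fibres may be singular, Pan and Trusiani \cite{PT} proved that, over a disc, the K\"ahler--Einstein potentials are uniformly bounded and converge smoothly on the regular locus. These results give no bound on derivatives in the direction of the base.

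The purpose of this article is to bound the full complex Hessian of the potentials from below, with no restriction on the klt singularities or on the dimension of the base.

\subsection*{Positivity}
Here a Fano variety is a klt projective variety with $-K_X$ ample. It is K-stable if and only if it has a K\"ahler--Einstein metric and finitely many automorphisms \cite{LTW,LXZ}. For a family of such varieties, let $\om_{\KE}$ be the curvature current of the induced metric on $-K_{\CX/B}$. Let $\om_{\WP}$ be the Weil--Petersson current on $B$ (see Section~\ref{sec:setting}).

\begin{bigthm}\label{A}
Let $\pi:\CX\to B$ be a $\mathbb Q$-Gorenstein family of K-stable Fano varieties over a complex manifold. Then $\om_{\KE}$ and $\om_{\WP}$ have continuous local potentials, and $\om_{\WP}\ge0$. For every open set $B'\Subset B$ there is a constant $C$ such that
\[
\om_{\KE}+C\,\pi^*\om_{\WP}\ge 0\qquad\text{on }\pi^{-1}(B').
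\]
\end{bigthm}

The correction term is necessary. Already for smooth families of relative dimension $n$, the form $\pi_*\om_{\KE}^{n+1}$ is a negative multiple of $\om_{\WP}$. Moreover, K-stability cannot be weakened to K-polystability. For $\BP(\mathcal O\oplus\mathcal O(1))\to\BP^1$ the Weil--Petersson form vanishes, whereas $-K_{\CX/B}$ is not nef.

\subsection*{Curvature of the moduli space}
The curvature tensor of the Weil--Petersson metric was computed by Siu \cite{Siu} and Schumacher \cite{Sch93}; see also \cite{Nau}. Cao--Sun--Zhang \cite{CSZ} remark that no bound on it is apparent in the Fano case. We normalize the metric by $\|A\|^2=\int_X|A|^2d\nu$, where $A$ is a harmonic Kodaira--Spencer form and $\nu$ is the K\"ahler--Einstein probability measure.

\begin{bigthm}\label{B}
On the moduli space of K-stable Fano manifolds, the Weil--Petersson metric has the following properties.
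\begin{enumerate}
\item Its holomorphic sectional curvature is at least $-2$.
\item Every K-stable Fano variety, possibly singular, has a neighborhood in the K-moduli space on which the bisectional curvature at the smooth members is bounded below.
\end{enumerate}
\end{bigthm}

Part (1) is a short consequence of the known curvature formula. Part (2) uses the uniformity in Theorem~\ref{A} across singular fibres.

\subsection*{Highlights of the proofs}
We use the convergence in families introduced in \cite{PT} and recalled in Section~\ref{sec:semi}. The following two properties are conjectured there. The first was proved in \cite{PT} for isolated singularities, and the second for rational K\"ahler classes. See \cite{PTT} for a related strong topology.

\begin{bigprop}\label{C}
Let $\pi:\CX\to B$ be a proper flat map to a complex manifold, with normal connected fibres, and let $\om$ be a K\"ahler form on $\CX$. If $b_k\to0$ and $u_k\in\PSH(X_{b_k},\om_{b_k})$ converges in families to $u_0\in\PSH(X_0,\om_0)$, then
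\[
\lim_{k}\ \sup_{X_{b_k}}u_k=\sup_{X_0}u_0
\qquad\text{and}\qquad
\limsup_k\E_{b_k}(u_k)\le\E_0(u_0).
\]
\end{bigprop}

In a smooth family, one differentiates the K\"ahler--Einstein equation twice along the base and inverts a Laplace operator. For singular fibres these derivatives are not available. Instead, we solve the homogeneous Monge--Amp\`ere equation over a small disc, with the K\"ahler--Einstein potentials as boundary values. On the central fibre, the solution is a supersolution of the K\"ahler--Einstein equation. Its excess mass is controlled by the Weil--Petersson current on the disc.

To conclude, we need an estimate that is \emph{linear} in the excess mass. A H\"older estimate would give nothing as the disc shrinks.

\begin{bigprop}\label{Dprop}
In the setting of Theorem~\ref{A}, fix a compact set $K\subset B$ and $M>0$. There are $m_0,C>0$ with the following property. Let $b\in K$, and let $\theta$ and $\nu$ be the K\"ahler--Einstein metric and probability measure of $X_b$. If $u$ is $\theta$-psh and satisfies
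\[
-m_0\le u\le M,\qquad (\theta+\ddc u)^n\le e^{-u}\theta^n,
\]
then $\displaystyle u\ge-C\log\int_{X_b}e^{-u}d\nu$.
\end{bigprop}

The constant comes from a compactness argument and is not effective. Our method does not treat strictly K-polystable fibres, and it gives no curvature bound on components of the moduli space whose general member is singular.

\subsection*{Organization of the article}
Section~\ref{sec:prelim} lists the known results that we use. Proposition~\ref{C} is proved in Section~\ref{sec:semi}. In Section~\ref{sec:cont} we deduce that the potentials are continuous on the total space. Section~\ref{sec:lin} proves Proposition~\ref{Dprop}, and Section~\ref{sec:disc} constructs the supersolutions. Theorems~\ref{A} and~\ref{B} follow in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pluripotential theory}
We write $\ddc=\frac{i}{2\pi}\partial\db$. On a normal compact K\"ahler variety $(X,\om)$ of dimension $n$ and volume $V$, set $\om_u=\om+\ddc u$ and
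\[
\MA(u)=V^{-1}\om_u^n,\qquad
\E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_Xu\,\om_u^j\wedge\om^{n-j}
\]
for bounded $u\in\PSH(X,\om)$. The energy $\E$ is extended to $\PSH(X,\om)$ by monotonicity. We freely use the comparison principle, integration by parts and the Bedford--Taylor convergence theorems \cite{GZ}, together with the following facts.

\begin{itemize}
\item[(P1)] For bounded $u,v$, one has $\E(u)\le\E(v)+\int(u-v)\MA(v)$ \cite{GZ}.
\item[(P2)] Let $u,v$ be bounded and let $\nu$ be a volume form on $X^{\reg}$. If $\MA(u)\ge f\nu$ and $\MA(v)\ge g\nu$, then $V^{-1}\om_u^j\wedge\om_v^{n-j}\ge f^{j/n}g^{1-j/n}\nu$ \cite{Din}.
\item[(P3)] Let $\mu$ be a probability measure with $\int e^{-\alpha(u-\sup u)}d\mu\le A$ for all $u\in\PSH(X,\om)$. Let $g$ be a probability density with $\|g\|_{L^2(\mu)}\le A$. Then the solution of $\MA(u)=g\mu$ has oscillation bounded in terms of $n,\alpha,A$ \cite[Thm.~A]{DGG}.
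\item[(P4)] A continuous $\om_{\FS}$-psh function on a subvariety of $\BP^N$ is a uniform limit of restrictions of smooth $\om_{\FS}$-psh functions on $\BP^N$. This follows from the extension theorem of \cite{CGZ}, regularization on $\BP^N$ and Dini's lemma.
\end{itemize}

\subsection{Families of Fano varieties}\label{sec:setting}
Theorem~\ref{A} is local on $B$, so we may work in the following situation.

\begin{setF}
The map $\pi:\CX\to B$ is flat and projective, $B$ is a complex manifold, and the fibres $X_b$ are K-stable Fano varieties of dimension $n$ and volume $V$. For some $\ell$, the divisor $-\ell K_{\CX/B}$ is Cartier and embeds $\CX$ in $\BP^N\times B$. We denote by $h$ the induced metric on $-K_{\CX/B}$, by $\om=\ell^{-1}\om_{\FS}$ its curvature, and by $\CZ$ the locus where $\pi$ is not smooth.
\end{setF}

The restriction of $h$ to $X_b$ defines an adapted measure $\mu_b$, which we do not normalize. The K\"ahler--Einstein potential is the unique bounded solution of
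\[
\MA_b(\vph_b)=e^{-\vph_b}\mu_b=:\nu_b .
\]
It is continuous on $X_b$ and smooth on $X_b^{\reg}$. Up to constants, it is the unique minimizer of the Ding functional
\[
\D_b(u)=-\E_b(u)-\log\int_{X_b} e^{-u}d\mu_b
\]
among functions of finite energy. Along geodesics, $\E_b$ is affine and $\D_b$ is convex \cite{BBEGZ}. Along a geodesic issuing from $0$, the supremum is affine as well. Finally, $\D_b$ is coercive: there are $\delta_b\in(0,1)$ and $C_b$ such that $\D_b(u)\ge-\delta_b\E_b(u)-C_b$ whenever $\sup u=0$ \cite{Dar,DG}.

Let $\vph$ be the function on $\CX$ whose restrictions are the $\vph_b$. The metric $he^{-\vph}$ is canonical, and $\om_{\KE}=\om+\ddc\vph$.

Let $(n+1)V\rho$ be a local weight of the Deligne pairing of $n+1$ copies of $(-K_{\CX/B},h)$. The function $\rho$ is continuous, commutes with base change, and satisfies $(n+1)V\ddc\rho=\pi_*\om^{n+1}$ \cite{Mor}. We set
\[
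\psi(b)=-\E_b(\vph_b)-\rho(b),\qquad \om_{\WP}=\ddc\psi .
\]
Thus $(n+1)V\psi$ is a weight of the metric induced by $he^{-\vph}$ on the CM line bundle. In a smooth family, $\om_{\WP}$ is the usual Weil--Petersson form (see Section~\ref{sec:curv}).

\section{Semi-continuity in K\"ahler families}\label{sec:semi}

In this section $\pi$ is as in Proposition~\ref{C}. Only the fibrewise positivity of $\om$ is used. Given $b_k\to0$, we write $X_k$, $\om_k$, $\E_k$ for the objects over $b_k$. Following \cite{PT}, a sequence $u_k\in\PSH(X_k,\om_k)$ \emph{converges in families} to $u_0$ if it converges in $L^1_{\loc}$ in the product charts of $\pi$ around points of $X_0^{\reg}$.

The volume of the fibres is constant. Hence a small neighborhood of $X_0^{\sing}$ has small $\om_k^n$-volume for all large $k$.

\subsection{The supremum}

\begin{lem}\label{hartogs}
A sequence with $\sup_{X_k}u_k=0$ has a subsequence that converges in families. If $u_k\to u_0$ in families, then $\sup u_k\to\sup u_0$, and
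\begin{equation}\label{eq:H}
\limsup_k u_k(x_k)\le u_0(x_0)\qquad\text{whenever }X_k\ni x_k\to x_0 .
\end{equation}
\end{lem}

\begin{proof}
Assume first that $u_k\le0$. Since $X_0^{\reg}$ is connected, a subsequence either converges in the product charts or tends to $-\infty$ locally uniformly in them. In the first case, the limit extends to $u_0\in\PSH(X_0,\om_0)$ by normality. In the second case, put $u_0\equiv-\infty$. We prove \eqref{eq:H} in both cases.

Choose a neighborhood $U$ of $x_0$ and a finite surjective map $(q,\pi):U\to\Omega\times B'$, where $\Omega\subset\mathbb C^n$ is a ball, such that $x_0$ is the only preimage of $(0,0)$. Write $\om=\ddc\gamma$ on $U$, and set
\[
v_k(z)=\max\{(\gamma+u_k)(x): x\in U\cap X_k,\ q(x)=z\}.
\]
Define $v_0$ in the same way. These functions are psh on $\Omega$ and uniformly bounded above.

Let $\Sigma\subset\Omega$ be the image of the singular and ramification points of $U\cap X_0$. It is a proper analytic subset. Near a point of $(\Omega\setminus\Sigma)\times\{0\}$, the map $(q,\pi)$ is a trivial covering, and its sheets are product charts. So $v_k\to v_0$ on $\Omega\setminus\Sigma$, and hence on $\Omega$. The classical Hartogs lemma gives
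\[
\limsup_k(\gamma+u_k)(x_k)\le\limsup_kv_k(q(x_k))\le v_0(0)=(\gamma+u_0)(x_0).
\]

If $\sup u_k=0$, apply this at maximum points. We obtain $u_0\not\equiv-\infty$ and $\sup u_0=0$. For a general convergent sequence, apply this conclusion to the subsequences of $u_k-\sup u_k$.
\end{proof}

\subsection{The energy}

\begin{proof}[Proof of Proposition~\ref{C}]
It remains to treat the energy. By Lemma~\ref{hartogs} and truncation, we may assume $-M\le u_k\le0$.

Let $q:Z\to X_0$ be a resolution that is an isomorphism over $X_0^{\reg}$. Choose a function $\chi\le-M$ that is smooth on $X_0^{\reg}$, tends to $-\infty$ along $X_0^{\sing}$, and satisfies $q^*(\om_0+\ddc\chi)\ge\om_Z$ for some K\"ahler form $\om_Z$. By Demailly's regularization, there are smooth functions $v_j$ on $Z$, decreasing to $u_0\circ q$, with $q^*\om_0+\ddc v_j\ge-\om_Z/j$. For $0<\eta<1$ and $j>1/\eta$, put
\[
v=\widetilde{\max}\big((1-\eta)v_j+\eta\chi,\,-M-1\big),
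\]
where $\widetilde{\max}$ is a regularized maximum that equals the maximum when its arguments differ by at least $1$.

The function $v$ is smooth, strictly $\om_0$-psh, and constant near $X_0^{\sing}$. It therefore has a smooth extension to $\CX$ that is constant near $X_0^{\sing}$. This extension is $\om_k$-psh on $X_k$ for large $k$. By (P1),
\[
\limsup_k\E_k(u_k)\le\lim_k\Big(\E_k(v)+\int_{X_k}(u_k-v)\MA_k(v)\Big)
=\E_0(v)+\int_{X_0}(u_0-v)\MA_0(v).
\]
Here the limit exists because all densities with respect to $\om_k^n$ are uniformly bounded.

As $j\to\infty$, the functions $v$ decrease. As $\eta\to0$, their limits increase almost everywhere to $u_0$. By the Bedford--Taylor theorems, the right-hand side tends to $\E_0(u_0)$.
\end{proof}

\section{Continuity of the K\"ahler--Einstein potentials}\label{sec:cont}

From now on we work in Setting (F). We need the estimates of \cite{DGG,PT} over a base of any dimension, together with continuity at the singular points.

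\subsection{Uniform integrability}

\begin{lem}\label{skoda}
Write $\mu_b=f_b\om_b^n$. Locally on $B$, there are $p>1$ and $\alpha,C>0$ such that
\[
\int_{X_b}f_b^p\om_b^n\le C,\qquad \int_{X_b}e^{-\alpha u}d\mu_b\le C,\qquad
\int_{X_b}e^{-\alpha su}d\mu_b\le Ce^{-\alpha(n+1)s^{n+1}\E_b(u)}
\]
for all $s\ge1$ and all $u\in\PSH(X_b,\om_b)$ with $\sup u=0$.
\end{lem}

\begin{proof}
\emph{Step 1: the densities.}
The family is locally pulled back from an algebraic $\mathbb Q$-Gorenstein family over a subvariety of a Hilbert scheme. So in this step we may assume that it is algebraic. We may also make a proper surjective base change.

Let $\mathfrak j$ be the ideal defined by the image of $(\Lambda^n\Omega_{\CX/B})^{\otimes\ell}\to\mathcal O(\ell K_{\CX/B})$. It is cosupported in $\CZ$, and $f_b$ is comparable to $|\mathfrak j|^{-2/\ell}$. Choose $\vep>0$ such that all pairs $(X_b,\mathfrak j^\vep)$ are klt. It suffices to bound $\int|\mathfrak j|^{-2\vep}d\mu_b$. By Fatou's lemma, it is enough to do so for general $b$.

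Apply semistable reduction \cite{ALT} after blowing up $\mathfrak j$. After an alteration of $B$, we obtain a smooth modification $Y\to\CX$ over a smooth base. In local coordinates, $Y\to B$ is given by $t_i=\prod_{j\in I_i}x_j$ for disjoint sets $I_i$, and the preimage of $\CZ$ lies in $\{\prod x_j=0\}$. Thus
\[
|\mathfrak j|^{-2\vep}\mu_b\le C\prod_j|x_j|^{2l_j}\,
\Big|\bigwedge_jd\log x_j\Big/\bigwedge_id\log t_i\Big|^2 .
\]
For $j\in I_i$, the exponent $l_j$ is the log discrepancy of $\{x_j=0\}$ with respect to $(\CX,\mathfrak j^\vep\cdot(t_i))$. For the remaining indices, it is the log discrepancy with respect to $(\CX,\mathfrak j^\vep)$.

By inversion of adjunction, these pairs are plt and klt respectively. So all $l_j$ are positive, except for at most one index in each $I_i$, where $l_j=0$. Eliminate one variable from each $I_i$, choosing that index if it occurs. The fibre integral is then bounded by a product of finite integrals $\int_{|x|<1}|x|^{2l_j-2}$.

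\emph{Step 2: the exponential bound.}
By compactness, there are finitely many linear projections $q_i:X_b\to\BP^n$, finite for all $b$ near a given point, such that $\om_b^n\le C\sum_iq_i^*\om_{\FS}^n$. Write $\om=\ell^{-1}q_i^*\om_{\FS}+\ddc\gamma_i$ with $\gamma_i\le0$ smooth.

The trace $\tau=(q_i)_*(u+\gamma_i)$ is psh with respect to a fixed multiple of $\om_{\FS}$, and $u\ge\tau\circ q_i$. The compactness statement of Lemma~\ref{hartogs} gives $\sup\tau\ge-C$. Skoda's uniform estimate on $\BP^n$ then bounds $\int e^{-\alpha'u}\om_b^n$ for some $\alpha'>0$. H\"older's inequality and Step 1 give the second estimate.

\emph{Step 3: functions of finite energy.}
We use the envelope argument of \cite{DGL}. We may assume $u$ bounded. Let $v$ be the largest $\om_b$-psh function below $su$. The measure $\MA(v)$ is carried by $\{v=su\}$, and on this set it is at most $s^n\MA(u)$. Hence
\[
\sup v\ge\int v\MA(v)\ge s^{n+1}\int u\MA(u)\ge(n+1)s^{n+1}\E_b(u).
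\]
Now apply Step 2 to $v-\sup v$.
\end{proof}

In particular, suppose that $u_k\to u_0$ in families, with $\sup u_k=0$ and $\E_k(u_k)$ bounded. Then $e^{-u_k}$ is bounded in $L^2(\mu_k)$, and Vitali's theorem gives
\begin{equation}\label{eq:DK}
\int_{X_k}e^{-u_k}d\mu_k\longrightarrow\int_{X_0}e^{-u_0}d\mu_0 .
\end{equation}

\subsection{Continuity on the total space}

\begin{prop}\label{cont}
The functions $\vph$ and $\psi$ are continuous. As $b\to b_0$, the potentials $\vph_b$ converge smoothly to $\vph_{b_0}$ on the regular locus. Moreover, locally on $B$ there is $C_0\ge1$ with the following property.
\begin{itemize}
\item[$(*)$] For each probability density $g$ with $\|g\|_{L^2(\nu_b)}\le2$, the equation $\MA_b(\vph_b+\zeta)=g\nu_b$ has a solution with $-C_0\le\zeta\le0$.
\end{itemize}
\end{prop}

\begin{proof}
Take $b_k\to0$ and put $u_k=\vph_k-\sup\vph_k$.

\emph{Step 1: uniform bounds.}
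We follow the variational argument of \cite{PT}. Suppose that $\E_k(u_k)<-M$ for infinitely many $k$. Let $v_k$ be the point of energy $-M$ on the geodesic from $0$ to $u_k$. Then $\sup v_k=0$ and, by convexity, $\D_k(v_k)\le\D_k(0)\le C$. A subsequence converges to some $v$, and Proposition~\ref{C} gives $\sup v=0$ and $\E_0(v)\ge-M$. By \eqref{eq:DK} and coercivity on $X_0$,
\[
M\le C+\log\int e^{-v}d\mu_0\le C'+(1-\delta_0)M .
\]
This is false for large $M$, so $\E_k(u_k)$ is bounded.

Since $\vph_k=u_k+\log\int e^{-u_k}d\mu_k$, Lemma~\ref{skoda} and (P3) show that $\vph$ is locally bounded. They also give $(*)$.

\emph{Step 2: upper semi-continuity.}
Let $u$ be a subsequential limit of $u_k$. For every smooth $\om$-psh function $v$ on $\BP^N$,
\[
\D_0(u)\le\liminf\D_k(u_k)\le\lim\D_k(v)=\D_0(v).
\]
By (P4), $u$ minimizes $\D_0$. Together with \eqref{eq:DK}, this shows that $\vph_k\to\vph_0$ in families. By \eqref{eq:H}, $\vph$ is upper semi-continuous.

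\emph{Step 3: lower semi-continuity.}
Fix $\eta\in(0,1/2)$. By (P4), choose a smooth $\om$-psh function $v$ with $\vph_0-\eta<v<\vph_0$ on $X_0$. The sets $\Omega_k=\{\vph_k<v\}$ satisfy $\nu_k(\Omega_k)\to0$. For large $k$, apply $(*)$ to $g=2\eta^{-n}1_{\Omega_k}+\text{const}$, and put
\[
v'=(1-\eta)v+\eta(\vph_k+\zeta).
\]
Then $\{\vph_k<v'\}\subset\Omega_k$, and $\MA(v')\ge2\MA(\vph_k)$ on $\Omega_k$. By the comparison principle, $\{\vph_k<v'\}$ has measure zero, so it is empty. Therefore $\vph_k\ge v-2\eta C_0$.

Thus $\vph$ is continuous. Near $X_0$ it is uniformly approximated by the smooth functions of (P4), so $b\mapsto\E_b(\vph_b)$ and $\psi$ are continuous too.

\emph{Step 4: smooth convergence.}
In a product chart, the weights $\phi_k$ of $he^{-\vph_k}$ in the frame $\partial_{z_1}\wedge\dots\wedge\partial_{z_n}$ all solve the same equation $\det(\phi_{i\bar j})=ce^{-\phi}$. They converge uniformly to the smooth, strictly psh solution $\phi_0$. Savin's small perturbation theorem \cite{Sav} gives local $C^{2,\alpha}$ bounds, and the Schauder estimates give smooth convergence.
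\end{proof}

\section{A linear stability estimate}\label{sec:lin}

Let $X=X_b$, $\theta=\om_b+\ddc\vph_b$ and $\nu=\nu_b$. In this section, $\MA$ is taken with respect to $\theta$. We write
\[
\Delta u=\frac{n\,\ddc u\wedge\theta^{n-1}}{\theta^n},\qquad
|\db u|^2_\theta=\frac{n\,\frac i{2\pi}\partial u\wedge\db u\wedge\theta^{n-1}}{\theta^n}.
\]

\subsection{Preparations}
The first lemma shows that the minimum of a supersolution cannot be confined to a set of small measure. The perturbation argument is in the spirit of \cite{GLZ}.

\begin{lem}\label{sublevel}
Let $u$ be a bounded $\theta$-psh function with $\MA(u)\le e^{-u}\nu$ and $m:=-\inf u\in(0,1]$. Then
\[
\nu\{u<-m/2\}\ge c_0:=(1+8C_0)^{-2n}.
\]
\end{lem}

\begin{proof}
Suppose that $\Omega=\{u<-m/2\}$ has measure less than $c_0$. Apply $(*)$ to $g=(1+8C_0)^n1_\Omega+\text{const}$, and put $v=\frac m{4C_0}\zeta$. By (P2), on $\Omega$ we have
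\[
\MA(v)\ge(1+2m)^n\nu,\qquad \MA(u)\le e^m\nu .
\]
Moreover $(1+2m)^n>e^m$, and $\{u<v-m/2\}\subset\Omega$. The comparison principle gives $u\ge v-m/2\ge-3m/4$, a contradiction.
\end{proof}

Next we need a form of Matsushima's theorem. The proof below requires no gradient estimate near $X^{\sing}$.

\begin{lem}\label{mats}
A bounded solution of $\Delta w+w=0$ on $X^{\reg}$ vanishes identically.
\end{lem}

\begin{proof}
Let $\chi\le0$ be an $\om_b$-psh function that is smooth on $X^{\reg}$ and tends to $-\infty$ along $X^{\sing}$. Since $\theta$ has bounded potentials, $\int_{\{\chi>-j\}}|\db\chi|^2_\theta\,d\nu=O(j)$. So the cutoffs of $\chi/j$ have Dirichlet energy tending to zero. Integrating by parts with these cutoffs gives
\begin{equation}\label{eq:eig}
\int w\,d\nu=0,\qquad\int|\db w|_\theta^2\,d\nu=\int w^2d\nu .
\end{equation}

Fix $\eta\in C_c^\infty(X^{\reg})$. For small real $s$, the measure $e^{-s\eta}\nu$ is a metric on $-K_{X^{\reg}}$ with positive curvature $\theta_s=\theta+s\,\ddc\eta$. The manifold $X^{\reg}$ carries a complete K\"ahler metric, and its holomorphic functions are constant. The H\"ormander--Demailly estimate \cite{Dem} therefore gives
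\[
Q(s):=\int|\db w|^2_{\theta_s}e^{-s\eta}d\nu-\min_{c}\int(w-c)^2e^{-s\eta}d\nu\ge0 .
\]
By \eqref{eq:eig}, $Q(0)=0$. Hence $Q'(0)=0$.

Let $\xi$ be the $(1,0)$-gradient of $w$. Using $\operatorname{Ric}\theta=\theta$ and $\Delta w=-w$, we compute
\[
\nabla_{\bar j}\nabla_i(\xi^i\bar\xi^{\bar j})
=(\Delta w)^2+2\operatorname{Re}\xi(\Delta w)+|\xi|^2+|\db\xi|^2
=w^2-|\xi|^2+|\db\xi|^2 .
\]
Since $\eta$ has compact support,
\[
0=Q'(0)=-\int\eta_{i\bar j}\,\xi^i\bar\xi^{\bar j}\,d\nu-\int\eta(|\xi|^2-w^2)\,d\nu=-\int\eta|\db\xi|^2d\nu .
\]
So $\xi$ is holomorphic. It extends to $X$ by normality, and it vanishes because $\operatorname{Aut}(X)$ is finite. Thus $w$ is constant, and hence zero.
\end{proof}

\subsection{Proof of Proposition~\ref{Dprop}}
For $u$ as in the statement, put $m=-\inf u$ and $\vep=\log\int e^{-u}d\nu$. Comparing total masses gives $\vep\ge0$, and so $m\ge0$.

Suppose that the proposition fails. Then there are $b_k\to0\in K$ and functions $u_k\le M$ on $X_k$ with
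\[
\MA(u_k)\le e^{-u_k}\nu_k,\qquad 0<m_k\to0,\qquad\vep_k/m_k\to0 .
\]
Set $w_k=u_k/m_k\ge-1$. We show that $w_k$ subconverges to a function excluded by Lemma~\ref{mats}.

\smallskip
\emph{Step 1: a linear inequality.}
Write $\MA(u_k)=(e^{-u_k}-h_k)\nu_k$. Then $0\le h_k\le e^{-u_k}$ and $\int h_kd\nu_k=e^{\vep_k}-1$. We have
\[
(e^{-u_k}-h_k)^{1/n}\ge e^{-u_k/n}(1-h_ke^{u_k})\ge1-u_k/n-e^Mh_k .
\]
By (P2), in the sense of measures,
\begin{equation}\label{eq:lin}
\Delta_kw_k+w_k\ge-r_k,\qquad\text{where } r_k=ne^Mh_k/m_k\ge0,\quad\int r_kd\nu_k\to0 .
\end{equation}
Since $\int e^{-u_k}d\nu_k\ge1$, we also have
\[
e^{-M}\int(u_k)_+d\nu_k\le\int(1-e^{-u_k})_+d\nu_k\le\int(e^{-u_k}-1)_+d\nu_k\le e^{m_k}-1 .
\]
So $w_k$ is bounded in $L^1(\nu_k)$.

\smallskip
\emph{Step 2: the upper tail.}
For $s\ge1$, put $F_k(s)=\int(w_k-s)_+d\nu_k$ and $a=a_k(s)=\nu_k\{w_k>s\}$. Then $a\le C/s$, and $a=-F_k'(s)$ for almost every $s$.

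We test \eqref{eq:lin} against an auxiliary Monge--Amp\`ere potential, as in the Green function estimates of \cite{GPSS,GT}. If $a>0$, apply $(*)$ to $g=a^{-1/2}1_{\{w_k>s\}}+1-a^{1/2}$. By (P2) and Kato's inequality,
\[
\Delta_k\zeta\ge n(g^{1/n}-1),\qquad \Delta_k(w_k-s)_+\ge-1_{\{w_k>s\}}(w_k+r_k).
\]
Both $\zeta$ and $m_k(w_k-s)_+$ are bounded $\theta_k$-psh functions, so we may integrate by parts:
\[
n(a^{-1/2n}-1)F_k(s)\le\int\zeta\,\Delta_k(w_k-s)_+\,d\nu_k\le C_0\Big(F_k(s)+sa+\int r_kd\nu_k\Big).
\]
Hence there are $s_0$ and $C_1$, independent of $k$, such that
\[
F_k(s)\le C_1s\,a_k(s)^{1+1/2n}+C_1\int r_kd\nu_k\qquad(s\ge s_0).
\]
As long as $F_k(s)>2C_1\int r_kd\nu_k$, this yields
\[
-\frac d{ds}F_k(s)^{1/(2n+1)}\ge c\,s^{-2n/(2n+1)} .
\]
The right-hand side is not integrable at infinity, and $F_k(s_0)$ is bounded. So there is $S$, independent of $k$, with
\begin{equation}\label{eq:tail}
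\int(w_k-S)_+\,d\nu_k\longrightarrow0 .
\end{equation}

\smallskip
\emph{Step 3: the limit.}
The function $(1-e^{-u_k})/m_k$ has integral $(1-e^{\vep_k})/m_k\to0$. It differs from $w_k$ by $O(m_k)$ on $\{w_k\le S+1\}$, and by at most $w_k$ elsewhere. With \eqref{eq:tail}, this gives $\int w_kd\nu_k\to0$.

The measure $(\Delta_kw_k+w_k)\nu_k$ therefore has total mass tending to zero. By \eqref{eq:lin}, so does its negative part. Hence its total variation tends to zero.

The metrics $\theta_k$ converge smoothly on the regular locus. By elliptic compactness, a subsequence of $w_k$ converges in $L^1_{\loc}$ to a solution of $\Delta_0w+w=0$ on $X_0^{\reg}$. By \eqref{eq:tail}, $-1\le w\le S$. Lemma~\ref{mats} gives $w=0$.

Now choose a compact subset of $X_0^{\reg}$ whose $\nu_0$-measure exceeds $1-c_0/2$. The convergence $w_k\to0$ on this set contradicts the bound $\nu_k\{w_k<-1/2\}\ge c_0$ of Lemma~\ref{sublevel}. \qed

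\section{The Dirichlet problem over a disc}\label{sec:disc}

In this section $B$ is a disc with coordinate $t$. Let $p:Y\to\CX$ be a projective log resolution that is an isomorphism outside $\CZ$. Write
\[
K_{Y/B}=p^*K_{\CX/B}+E^+-E^-,
\]
with $E^\pm$ effective and without common components. Outside a discrete set $\Sigma\subset B$, the map $Y\to B$ is smooth and the exceptional divisor $E$ has relative simple normal crossings. There, the coefficients of $E^-$ are less than $1$.

Fix $t_0\notin\Sigma$. Let $\BD_r$ be the disc of radius $r$ centered at $t_0$, and let $\Av_r$ denote the average over $\partial\BD_r$.

\begin{prop}\label{disc}
Let $m_0>0$, and assume $|\vph|\le M_0$. For all small $r$, there is a bounded function $\Phi\in\PSH(X_{t_0},\om_{t_0})$ with the following properties.
\begin{enumerate}
\item $-m_0\le\Phi-\vph_{t_0}\le2M_0+1$.
\item Let $\sigma$ be a holomorphic section over $\overline\BD_r$, with values in an open subset of $\CX\setminus\CZ$ on which $\om=\ddc\gamma$. Then $(\gamma+\Phi)(\sigma(t_0))\le\Av_r\big((\gamma+\vph)\circ\sigma\big)$.
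\item $\E_{t_0}(\vph_{t_0})-\E_{t_0}(\Phi)=\Av_r\psi-\psi(t_0)$.
\item $\MA_{t_0}(\Phi)\le e^{-\Phi}\mu_{t_0}$.
\end{enumerate}
\end{prop}

The main point is (4). We adapt the Bergman kernel argument of Berman--Berndtsson \cite{BB} to the positive part of the entropy. The exceptional divisor is handled by perturbing the class, as in \cite{DL,PTT}.

\begin{proof}
We work on the part $Y_r$ of $Y$ lying over $\overline\BD_r$, and we omit $p^*$. Let $\om_Y$ be a K\"ahler form that is the curvature of a line bundle. For rational $\vep\in(0,1)$, put $\om_\vep=\om+\vep\om_Y$, and let $V_\vep$ be its volume on the fibres.

\smallskip
\emph{Step 1: smooth boundary values.}
Choose smooth positive relative volume forms $\kappa^\vep$ such that
\[
\kappa^\vep\le\frac V{V_\vep}e^{-2\vph}\mu+\vep^{n+1}\om_Y^n,
\]
and $\kappa^\vep\to e^{-2\vph}\mu$ locally uniformly outside $E$. Their densities are bounded in $L^q(Y_t)$ for some $q>1$, uniformly in $t$. By the Aubin--Yau theorem, there is a smooth function $u^\vep$ on $Y_r$ solving, on every fibre,
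\[
V_\vep^{-1}(\om_\vep+\ddc u^\vep)^n=e^{u^\vep}\kappa^\vep .
\]
On each fibre, $(\om_\vep+\ddc\vph)^n\ge Ve^{-\vph}\mu+\vep^n\om_Y^n$. So $\vph$ is a subsolution for small $\vep$, and $u^\vep\ge\vph$.

Moreover $\int_{Y_t}(e^{u^\vep}-e^\vph)\kappa^\vep\to0$ uniformly in $t$. Hence $u^\vep\to\vph$ in $L^1_{\loc}$ on the fibres, outside $E$. Since $\vph$ is continuous, the Hartogs lemma shows that $u^\vep\to\vph$ uniformly on $Y_r$.

\smallskip
\emph{Step 2: the homogeneous equation.}
For $A$ large, $u^\vep+A(|t-t_0|^2-r^2)$ is strictly $\om_\vep$-psh on $Y_r$. The boundary of $Y_r$ is Levi flat. By \cite{Che,Blo}, there is a continuous $\om_\vep$-psh function $\Phi^\vep$ on $Y_r$, equal to $u^\vep$ on the boundary, such that
\[
T:=\om_\vep+\ddc\Phi^\vep\ \text{ has bounded coefficients and }\ T^{n+1}=0 .
\]
It is the largest $\om_\vep$-psh function with these boundary values.

Choose $\vep_j\downarrow0$ with $0\le u^{\vep_j}-\vph\le2^{-j}$. By maximality, the sequence $\Phi^{\vep_j}+2^{1-j}$ decreases. Let $\Phi$ be its limit on $Y_{t_0}$. It is $\om$-psh, so it descends to $X_{t_0}$.

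By (P4) and the continuity of $\vph$, for small $r$ there is a smooth $\om$-psh function $v$ with $\vph-m_0\le v\le\vph$ on $Y_r$. Maximality gives $\Phi^\vep\ge v$. On the other hand, $\Phi^\vep+A'|t-t_0|^2$ is subharmonic with respect to $\om_Y$, for some $A'$ independent of $\vep$ and of small $r$. So $\Phi^\vep\le\sup u^\vep+A'r^2$. This proves (1).

Property (2) is the limit of the submean inequalities for $\Phi^\vep$ along $\sigma$.

Let $\E^\vep_t$ be the energy with respect to $\om_\vep$. The function $t\mapsto\E^\vep_t(\Phi^\vep)$ is continuous on $\overline\BD_r$, and
\[
(n+1)V_\vep\,\ddc\E^\vep_t(\Phi^\vep)=\pi_*(T^{n+1}-\om_\vep^{n+1})=-\pi_*\om_\vep^{n+1}.
\]
Apply Jensen's formula and let $\vep=\vep_j\to0$. This gives $\E_{t_0}(\Phi)+\rho(t_0)=-\Av_r\psi$, which is (3).

\smallskip
\emph{Step 3: a subharmonic function.}
Fix $\vep$. For $k$ large and divisible, $kT$ is the curvature of a continuous metric on a line bundle $L_k$. Let $\beta_{k,t}$ be the Bergman probability measure of $H^0(Y_t,K_{Y_t}+L_k)$. It is positive and continuous on $Y_r$. We use two known facts.
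\begin{itemize}
\item The relative Bergman kernel is log-psh \cite{BP}, so $\ddc\log\beta_k\ge-kT$.
\item Since $T$ has bounded coefficients, on each fibre $\beta_{k,t}\to V_\vep^{-1}T_t^n$ in $L^1$, with densities bounded uniformly in $k$ \cite[Thm.~2.1]{BB}.
\end{itemize}
Define
\[
G_k=\log^+\frac{\beta_k}{e^{-\Phi^\vep}\mu},\qquad
H_k(t)=\int_{Y_t}G_k\,T_t^n,\qquad R=\vep\om_Y+[E^+].
\]
We have $\ddc\log\mu=-\om+[E^+]-[E^-]$. So both terms of the maximum defining $G_k$ have $\ddc$ at least $-kT-R$. The same then holds for $G_k$. Since $T^{n+1}=0$ and $T$ has bounded coefficients,
\[
\ddc(G_kT^n)\ge-R\wedge T^n,\qquad\text{hence}\qquad\ddc H_k\ge-\pi_*(R\wedge T^n).
\]
Write $\pi_*(R\wedge T^n)=\ddc e_\vep$, where
\[
e_\vep(t)=\sum_{j=0}^{n-1}\int_{Y_t}\Phi^\vep R\wedge T^j\wedge\om_\vep^{n-1-j}+e'_\vep(t)
\]
and $e'_\vep$ is the Green potential of $\pi_*(R\wedge\om_\vep^n)$ on $\BD_r$.

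The fibres $X_t$ are normal, so $\dim p(E\cap Y_t)\le n-2$. Hence $\om^{n-1}$ vanishes on $E\cap Y_t$, and $\om^n$ vanishes on $E$. Since $\Phi^\vep$ is uniformly bounded, $|e_\vep|\le C\vep$.

The function $e_\vep$ is continuous on $\overline\BD_r$. So is $H_k$. Indeed, $G_k$ is continuous outside $E$ with at most logarithmic growth along $E$, and the measures $T_t^n$ vary weakly continuously with bounded densities. The submean inequality for $H_k+e_\vep$ now gives
\[
H_k(t_0)\le\Av_rH_k+2C\vep .
\]
Since $\beta_{k,t}$ has mass one, the functions $H_k$ are bounded uniformly in $k$ and $t$. Letting $k\to\infty$, we obtain
\begin{equation}\label{eq:sub}
H^\vep(t_0)\le\Av_rH^\vep+2C\vep,\qquad\text{where}\quad
H^\vep(t)=\int_{Y_t}\log^+\Big(\frac{V_\vep^{-1}T_t^n}{e^{-\Phi^\vep}\mu_t}\Big)T_t^n .
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Over $\partial\BD_r$, Step 1 shows that the logarithm in $H^\vep$ is at most
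\[
2(u^\vep-\vph)+\log\big(1+\vep^{n+1}e^{2\vph}\om_Y^n/\mu\big).
\]
This tends to zero in $L^{s}(Y_t)$ for every finite $s$, uniformly in $t$. The densities of $T_t^n$ over $\partial\BD_r$ are bounded in $L^q$. So $\Av_rH^\vep\to0$, and \eqref{eq:sub} gives $H^\vep(t_0)\to0$.

Since $(x-1)_+\le x\log^+x$, the positive part of $V_\vep^{-1}T_{t_0}^n-e^{-\Phi^\vep}\mu_{t_0}$ has mass tending to zero. Along $\vep=\vep_j$, these measures converge weakly to $\MA_{t_0}(\Phi)-e^{-\Phi}\mu_{t_0}$. This proves (4).
\end{proof}

\section{Geometric applications}\label{sec:app}

\subsection{Positivity of the K\"ahler--Einstein current}

\begin{proof}[Proof of Theorem~\ref{A}]
Continuity was proved in Proposition~\ref{cont}. We work over a relatively compact coordinate ball $B'\subset B$, on which $|\vph|\le M_0$. Let $m_0$ and $C$ be given by Proposition~\ref{Dprop} for $K=\overline{B'}$ and $M=2M_0+1$.

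Restrict the family to an affine disc in $B'$, and let $t_0$ be a point outside the corresponding discrete set $\Sigma$. For small $r$, take $\Phi$ as in Proposition~\ref{disc}, and put $u=\Phi-\vph_{t_0}$. By (1) and (4), $u$ satisfies the hypotheses of Proposition~\ref{Dprop}. Since $\vph_{t_0}$ minimizes $\D_{t_0}$, property (3) gives
\[
0\le\log\int e^{-u}d\nu_{t_0}=\log\int e^{-\Phi}d\mu_{t_0}
\le\E_{t_0}(\vph_{t_0})-\E_{t_0}(\Phi)=\Av_r\psi-\psi(t_0).
\]
So $\psi$ is subharmonic on the disc outside $\Sigma$. Being continuous, it is subharmonic on the whole disc. Hence $\om_{\WP}\ge0$.

Proposition~\ref{Dprop} now yields
\[
\vph_{t_0}\le\Phi+C\big(\Av_r\psi-\psi(t_0)\big).
\]
Let $\gamma$ be a local potential of $\om$, and set $\Psi=\gamma+\vph+C\psi\circ\pi$. By (2), for every local section $\sigma$ avoiding $\CZ$ and all small $r$,
\[
\Psi(\sigma(t_0))\le\Av_r(\Psi\circ\sigma).
\]
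Thus $\Psi\circ\sigma$ is subharmonic outside $\Sigma$, and everywhere by continuity.

The constant $C$ does not depend on the disc. In a product chart of $\CX\setminus\CZ$, every non-vertical complex line is a section over such a disc. So the continuous function $\Psi$ is psh on $\CX\setminus\CZ$. Since $\CX$ is normal, $\Psi$ is psh across $\CZ$ as well.
\end{proof}

\subsection{Curvature of the Weil--Petersson metric}\label{sec:curv}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $X$ be a K-stable Fano manifold. Its Kuranishi space is smooth, with tangent space $H^1(X,T_X)=H^1(X,\Omega_X^{n-1}(-K_X))$. Let $\Box$ be the $\db$-Laplacian, so that $\Box=-\Delta$ on functions. By the Lichnerowicz--Matsushima theorem, its nonzero eigenvalues on functions exceed $1$. Hence, for every smooth function $f$,
\begin{equation}\label{eq:res}
\langle(\Box-1)^{-1}f,f\rangle_{L^2(\nu)}\ge-\Big|\int f\,d\nu\Big|^2 .
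\end{equation}

Represent a tangent vector by a harmonic form $A$. Let $c_A$ be the value of $\om_{\KE}$ on its horizontal lift. Schumacher's computation \cite{Sch12}, with the sign of the Fano case (see \cite{Ber}), gives
\[
(\Box-1)c_A=|A|^2 .
\]
In particular $\om_{\WP}(A,\bar A)=-\int c_A\,d\nu=\|A\|^2$.

We apply Naumann's curvature formula \cite[Thm.~1]{Nau} for $R^{n-p}\pi_*\Omega^p_{\CX/B}(L)$, with $p=n-1$ and $L=-K_{\CX/B}$. For harmonic forms $A$ and $A'$, it reads
\begin{multline*}
R(A,\bar A,A',\bar A')=\int c_A|A'|^2d\nu
+\langle(\Box+1)^{-1}(A\cup A'),A\cup A'\rangle\\
+\langle(\Box-1)^{-1}(A'\cdot\bar A),A'\cdot\bar A\rangle,
\end{multline*}
where $A'\cdot\bar A$ is the pointwise inner product. The second term is non-negative. By \eqref{eq:res}, the third is at least $-\|A\|^2\|A'\|^2$.

If $A'=A$, then \eqref{eq:res} with $f=|A|^2$ bounds the first term below by $-\|A\|^4$. This proves (1).

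For (2), embed the given variety $X_0$ by a sufficiently divisible multiple of $-K_{X_0}$. Take a neighborhood of $[X_0]$ in the locus of the Hilbert scheme that parametrizes its $\mathbb Q$-Gorenstein deformations. By openness of K-stability \cite{BL}, we may assume that all its members are K-stable. At the smooth members, this locus is smooth and the Kodaira--Spencer map is surjective.

Resolve the reduced locus by a proper map that is an isomorphism over its smooth points, and apply Theorem~\ref{A} to the pulled-back family. On a smaller neighborhood of $[X_0]$, we obtain one constant $C$ such that $c_A\ge-C\|A\|^2$ for every smooth member and every $A$. Therefore
\[
R(A,\bar A,A',\bar A')\ge-(C+1)\|A\|^2\|A'\|^2 . \qedhere
\]
\end{proof}

\end{document}
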